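\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ex}{\operatorname{e}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{notations}{Notations and conventions}
\numberwithin{equation}{section}

\begin{document}

\title{Generic Complex Transseries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A field of complex transseries depends on the choice, for each infinite monomial $\fm$, of the half-plane of numbers $c$ for which $\ex^{c\fm}$ is infinite. All these fields are models of a complex analogue of the theory of closed $H$-fields. That theory is shown to be undecidable, but to have a decidable model companion. It follows that one can decide whether a system of algebraic differential equations and asymptotic inequalities is solvable in complex transseries for some choice of half-planes. Solvability for every choice is undecidable.
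\end{abstract}

\maketitle

\section*{Introduction}

\noindent
The differential field $\T$ of transseries contains a nonzero solution of $y'=ay$ for every $a\in\T$. This property is lost in its algebraic closure $\T[i]$, where $y'=iy$ has only the zero solution. Van der Hoeven \cite{H} restored it by admitting monomials like $\ex^{ix}$. This leads to \emph{complex transseries}, such as
$$\ex^{i\ex^{(1+i)x}}\ +\ 3i\,x^{i}\ex^{ix^2}\ +\ \frac1x\ +\ \frac{i}{x^2}\ -\ \frac{2}{x^3}\ +\ \cdots .$$
To say which term dominates, one has to make choices. For each infinite monomial $\fm$, the numbers $c\in\C$ for which $\ex^{c\fm}$ is infinite form a half-plane, and any half-plane is allowed. The choices are nested: whether $\ex^{ix}$ is infinite, and so needs a half-plane of its own, depends on the choice made for $x$. Thus there is a large family of fields of complex transseries.

Aschenbrenner, van den Dries, and van der Hoeven \cite{ADH} proved that the theory of $\T$ is model complete and decidable. They identified the existentially closed $H$-fields as the Liouville closed, $\omega$-free, newtonian ones. In the introduction to their book they raise the question of the model theory of complex transseries. We answer it here for the whole family at once.

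\begin{notations}
We let $k,l,m,n$ range over natural numbers, unless indicated otherwise, and use the terminology of \cite{ADH} and \cite{R}. For a valued differential field $E$ we write $C_E$ for its constant field and $v\colon E^\times\to\Gamma_E$ for its valuation. The relations $f\preceq g$, $f\prec g$, $f\asymp g$, $f\sim g$ mean $vf\ge vg$, $vf>vg$, $vf=vg$, $f-g\prec g$, respectively. We set $f^\dagger:=f'/f$ and $E^\dagger:=\{f^\dagger:f\in E^\times\}$, and abbreviate ``differentially'' by ``d''.
\end{notations}

\noindent
Roughly speaking, a \emph{closed complex $H$-field} is an algebraically closed, $\omega$-free, newtonian differential-valued field $K$ with $K^\dagger=K$ and with constant field $R[i]$, $R$ real closed. In addition, the logarithmic derivatives of infinite elements are required to fill a half-plane at each value where they occur. Section~\ref{prelim} has the precise definition. Every field of complex transseries is an example. Our main result, proved in Section~\ref{companion}, is the following.

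\begin{theorem}\label{main}
The theory of closed complex $H$-fields has a model companion, and this model companion is decidable.
\end{theorem}

\noindent
By a \emph{system} we mean a boolean combination of conditions $P(y)=0$ and $P(y)\preceq Q(y)$, where $P,Q$ are differential polynomials over $\Q[x]$ in a tuple $y$ of unknowns. Van der Hoeven \cite{H} gave a Newton polygon algorithm for one equation in one unknown. In Section~\ref{series} we settle the decision problem for arbitrary systems.

\begin{theorem}\label{solve}
There is an algorithm that decides whether a given system has a solution in some field of complex transseries. No algorithm decides whether it has a solution in every such field.
\end{theorem}

\noindent
The proof of the second part also shows that the theory of closed complex $H$-fields is itself undecidable.

\subsection*{What is different from the real case?}
The half-planes are indexed by elements of the value group. As shown in \cite{R}, the value group of $\T$ carries more structure than its asymptotic couple does. In fact the map $vf\mapsto f^\dagger$ identifies it with a quotient of the additive group of the field. So the half-planes interact with all of the field structure.

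Winkler \cite{W} and Chatzidakis and Pillay \cite{CP} showed how to add a generic function or predicate to a model complete theory. Their method does not apply here, because changing one half-plane changes the field itself. We work instead with fields in which only some half-planes have been chosen. The task is to embed a given field so that the values which still need a half-plane never collide with values that already have one.

The division of extensions into cases is taken from \cite[Chapter~16]{ADH} and \cite[Section~4]{R}, and we rely on the newtonization theory of \cite{ADH}. The new ingredients are the free embeddings of Section~\ref{free}, the deformation argument of Lemma~\ref{imm}, and the effective axiomatization of Section~\ref{companion}.

\section{Preliminaries}\label{prelim}

\noindent
A \emph{dv-field} is a differential-valued field of $H$-type. This is a valued differential field $E$ of characteristic $0$ in which every $f\asymp1$ satisfies $f\sim c$ for some $c\in C_E$, and in which for all nonzero $f,g\prec1$,
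$$f\prec g\ \Longleftrightarrow\ f'\prec g',\qquad f\prec g\ \Longrightarrow\ f^\dagger\succeq g^\dagger.$$
Extensions, subfields, and embeddings refer to dv-fields, unless indicated otherwise. Setting $\psi(vf):=v(f^\dagger)$ makes $\Gamma_E$ an $H$-couple in the sense of \cite{R}. We put $\Psi_E:=\psi(\Gamma_E^{\neq})$. The map $\gamma\mapsto\gamma':=\gamma+\psi(\gamma)$ is strictly increasing on $\Gamma_E^{\ne}$.

Suppose $E$ has asymptotic integration, that is, this map is onto $\Gamma_E$. Call $s\in E$, and also its value, \emph{active} if $vs\le\beta$ for some $\beta\in\Psi_E$. Being active is unaffected by passing to an extension with asymptotic integration. The inactive elements form a $C_E$-linear subspace $I$, and $\equiv$ denotes congruence modulo $I$. For $f,g\in E^\times$ and active values $\mu,\nu$ we have
\begin{align}
f\asymp g\ &\Longleftrightarrow\ f^\dagger\equiv g^\dagger,\label{dagger}\\
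\mu<\nu\ &\Longrightarrow\ \psi(\nu-\mu)>\mu.\label{contract}
\end{align}
The second statement holds because $(\nu-\mu)'>\Psi_E$.

\subsection*{Results from the literature}
We use the first-order properties \emph{$\omega$-free} and \emph{newtonian} only through the results quoted here and in Lemma~\ref{hahn}. Bracketed numbers refer to \cite{ADH}. Call a dv-field \emph{good} if it is $\omega$-free, newtonian, and algebraically closed.

\begin{enumerate}
\item[(F1)] Let $E$ be $\omega$-free. Then $E$ has asymptotic integration. Every d-algebraic extension of $E$ is $\omega$-free, and so is every subfield $F$ with $\Gamma_F^{<}$ cofinal in $\Gamma_E^{<}$. A dv-field with asymptotic integration that is a union of grounded subfields is $\omega$-free. [11.6.8, 11.7.3, 13.6.1, 11.7.20, 11.7.15]

\item[(F2)] Let $E$ be $\omega$-free with $C_E$ algebraically closed. Then $E$ has a \emph{hull}: a good d-algebraic extension with constant field $C_E$ and value group $\Q\Gamma_E$. Each hull embeds over $E$ into every good extension of $E$. (Apply [14.0.1, 14.5.4] to the algebraic closure of $E$; see also \cite{PC}.)

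\item[(F3)] In a good field $E$ every element is a derivative and $I\subseteq E^\dagger$. The union of a chain of good fields is good. [14.2.2, 14.2.5, 13.6.13]

\item[(F4)] Let $D\supseteq C_E$ be a field with trivial derivation. The valuation of $E$ extends uniquely to a valuation of $E(D)$ that is trivial on $D$. This gives a dv-field with constant field $D$ and value group $\Gamma_E$. An embedding of $E$ into a dv-field and an embedding of $D$ into its constants that agree on $C_E$ combine to an embedding of $E(D)$. [4.6.16, 10.5.15]

\item[(F5)] Let $E$ be good, and let $y\notin E$ lie in an extension. If $v(y-E)$ has no maximum, then $y$ is d-transcendental over $E$, the extension $E\langle y\rangle$ is immediate, and the function $a\mapsto v(y-a)$ on $E$ determines $\big(E\langle y\rangle,y\big)$ up to isomorphism over $E$. [14.0.2, 11.4.7, 11.4.8]

\item[(F6)] Let $E$ be $\omega$-free. Call $z$ in an extension \emph{slow over $E$} if $1\prec z\prec f$ for all $f\succ1$ in $E$. Such $z$ is d-transcendental over $E$. Let $(z_n)$ be a \emph{logarithmic sequence} for $z$, that is, $z_0=z$ and $z_{n+1}'=z_n^\dagger$. Then $E_z:=E\langle z\rangle(z_1,z_2,\dots)$ is $\omega$-free, with constant field $C_E$ and value group
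$$\Gamma_E\oplus\Z\,vz^\dagger\oplus\textstyle\bigoplus_n\Z\,vz_n .$$
The values $vz_n^\dagger$ are increasing and cofinal in $\Psi_{E_z}$, and $\big(E_z,(z_n)\big)$ is unique up to isomorphism over $E$. [13.6.7, 11.7.15--11.7.17]
\end{enumerate}

\noindent
In (F5), if $v(y-E)$ does have a maximum $v(y-b)$, we call $b$ a \emph{best approximation} to $y$ in $E$. Then $y-b\not\sim a$ for all $a\in E$. By (F6), the set $\Gamma_E^{<}$ stays cofinal among the negative values in any d-algebraic extension of an $\omega$-free $E$. By \eqref{dagger} and (F3), for good $E$ and $g\neq0$ in an extension,
\begin{equation}\label{newvalue}
g^\dagger\in E\setminus E^\dagger\ \Longrightarrow\ vg\notin\Gamma_E .
\end{equation}

\subsection*{Oriented fields}
For a real closed field $R$, put
$$H^{\pm}\ :=\ \{a+bi\in R[i]:\ a>0,\text{ or }a=0<\pm b\}.$$
A \emph{half-plane} is a set $cH^{\pm}$ with $c\in R[i]^\times$. The half-planes in $\C$ are exactly the positive cones of the orderings of $\C$ as a real vector space. We let $\eps$ range over $\{+,-\}$.

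An \emph{oriented field} is a good field $E$ together with an element $i$, a real closed field $R_E$ such that $C_E=R_E[i]$ and $i^2=-1$, and disjoint sets $P_E^+,P_E^-$ of active elements, subject to two conditions. To state them, call $s\in E$ \emph{positive} if $s\sim cu$ for some $\eps$, $u\in P_E^\eps$, and $c\in H^\eps$.
\begin{enumerate}
\item[(O1)] If $u\in P_E^\eps$, then the elements of $P_E^+\cup P_E^-$ with value $vu$ are the $w\sim ru$ with $r\in R_E^{>}$, and they all lie in $P_E^\eps$.
\item[(O2)] If $g\succ1$, then $g^\dagger$ is positive.
\end{enumerate}
The elements of $S_E:=v(P_E^+\cup P_E^-)$ are the \emph{oriented values}. At each of them the positive elements form a half-plane, and (O2) gives $\Psi_E\subseteq S_E$. An active value outside $S_E$ can be oriented in any way we like without violating the axioms.

An \emph{oriented extension} of $E$ is an oriented field $E'$ extending the dv-field $E$, with the same $i$, such that $R_E\subseteq R_{E'}$ and $P_E^\eps\subseteq P_{E'}^\eps$. The oriented fields form a recursively axiomatized class in the language
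$$\cL\ =\ \{0,1,+,-,\cdot,\partial,\preceq,i,R,P^+,P^-\}.$$

A \emph{closed complex $H$-field}, or \emph{closed field} for short, is an oriented field $K$ with $K^\dagger=K$. In that case $S_K=\Psi_K$ is the set of all active values. Hence between closed fields, oriented extensions are the same as extensions of $\cL$-structures.

For $\phi\in K^\times$, \emph{rescaling by $\phi$} means replacing $\partial$ by $\phi\partial$ and $P^\eps$ by $\phi P^\eps$. This preserves being closed, since $\omega$-freeness and newtonianity are invariant under compositional conjugation.

\section{Extensions of Oriented Fields}\label{ext}

\noindent
\emph{In this section $E$ is an oriented field.} We first describe where new exponentials belong in the value group.

\begin{lemma}\label{couple}
Suppose all active values are oriented. Order $V:=E/I$ by declaring $s+I<0$ when $s$ is positive. Set $\psi(s+I):=vs$ for active $s$, and identify $va\in\Gamma_E$ with $a^\dagger+I$. Then $(V,\psi)$ is an $H$-couple extending $(\Gamma_E,\psi)$.
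\end{lemma}

\begin{proof}
A sum of positive elements is positive, and positivity is invariant under $\sim$. So $V$ is an ordered group and $\psi$ is a convex valuation on it. The identification is an embedding of ordered groups by \eqref{dagger} and (O2).

It remains to check that $\alpha+\psi(\alpha)>\psi(\beta)$ for $\alpha>0$ and $\beta\ne0$. We may assume $\psi(\alpha)<\psi(\beta)$. Then \eqref{contract} gives $\psi\big(\psi(\beta)-\psi(\alpha)\big)>\psi(\alpha)$, so $\psi(\beta)-\psi(\alpha)<\alpha$.
\end{proof}

\noindent
Call a triple $(s,u,\eps)$ with $s,u\in E$ \emph{admissible} if
\begin{itemize}
\item $u$ is active, and either $vu\notin S_E$ or $u\in P_E^\eps$;
\item every active element of $s+E^\dagger$ has its value in $S_E\cup\{vu\}$.
\end{itemize}
If $s_1\succ s_2$ lie in $s+E^\dagger$ and $s_1$ is active, then $vs_1=v(s_1-s_2)\in\Psi_E$. So $s+E^\dagger$ has at most one active value outside $S_E$. Hence every $s$ belongs to an admissible triple, and if there is such an exceptional value, we may orient it as we please.

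\begin{lemma}\label{exp}
Let $(s,u,\eps)$ be admissible. Then $E$ has a d-algebraic oriented extension $E'$ with the same constants such that
\begin{equation}\label{outcome}
s\in (E')^\dagger,\qquad u\in P_{E'}^\eps,\qquad S_{E'}=S_E\cup\{vu\}.
\end{equation}
\end{lemma}

\begin{proof}
Orient $vu$ by $(u,\eps)$. We are done if $s\in E^\dagger$, so assume otherwise. Temporarily orient all other active values too, and form $V$. Then $s+I\notin\Gamma_E$ by (F3), and $\Gamma_E$ is divisible. Let $g$ be transcendental over $E$. Extend the derivation and the valuation to $E(g)$ by $g^\dagger:=s$ and $vg:=s+I\in V$.

Call $t=ag^k$, with $a\in E^\times$ and $k\in\Z$, a \emph{term}. Then $t^\dagger\in E$ and $vt=t^\dagger+I$. So $v(t')=(vt)'$ if $t\not\asymp1$, and this exceeds $\psi(V^{\ne})$ if $t\prec1$. Any $f\in E(g)^\times$ has the form $t(1+e_1)/(1+e_2)$, where $t$ is a term and $e_1,e_2$ are sums of terms $\prec1$. Hence $v(f^\dagger-t^\dagger)>\psi(V^{\neq})$. For $f\not\asymp1$ this gives $f^\dagger\sim t^\dagger$ and $v(f')=(vf)'$. As $V$ is an $H$-couple, $E(g)$ is a dv-field with constant field $C_E$.

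Let $E'$ be a hull of $E(g)$. If $f\succ1$ in $E'$, then $f^\dagger\sim t^\dagger/n$ for some $n\ge1$ and some term $t\succ1$. The element $t^\dagger$ is positive, and it lies in $E^\dagger$ or in a nonzero integer multiple of $s+E^\dagger$. Its value is therefore in $S_E\cup\{vu\}$. So (O2) holds when we keep only the orientations of these values.
\end{proof}

\noindent
Iterating this lemma and taking unions gives:

\begin{cor}\label{closure}
The oriented field $E$ has a closed d-algebraic oriented extension with the same constants.
\end{cor}

\begin{lemma}\label{const}
For each real closed field $R\supseteq R_E$ there is a d-algebraic oriented extension $E'$ of $E$ with $R_{E'}=R$, $\Gamma_{E'}=\Gamma_E$, and $S_{E'}=S_E$.
\end{lemma}

\begin{proof}
Take a hull of $E(R[i])$ and extend the sets $P^\eps_E$ as dictated by (O1). Condition (O2) persists by \eqref{dagger}.
\end{proof}

\begin{lemma}\label{slow}
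Let $K$ be closed. Then $K$ has an oriented extension $E'$ that is a hull of $K_z$, with $z$ slow over $K$, such that all $z_n^\dagger$ lie in $P^+_{E'}$ and
$$S_{E'}\ =\ \Psi_K\cup\{vz_n^\dagger:n=0,1,2,\dots\}.$$
\end{lemma}

\begin{proof}
A slow element and a logarithmic sequence for it exist in an elementary extension of $K$. Take a hull $E'$ of $K_z$ and orient it as stated. We check (O2) for $f\succ1$.

If $vf\in\bigoplus_n\Q\,vz_n$, then $f^\dagger\sim qz_n^\dagger$ for some $n$ and some rational $q>0$. Suppose $vf$ is not in this group, whose elements are infinitesimal with respect to $\Gamma_K$. We have $\Psi_K<vz^\dagger<(\Gamma_K^{>})'$, so $\Gamma_K$ is dense in $\Gamma_K+\Q\,vz^\dagger$ by \cite[Lemma~2.3, Corollary~2.4]{R}. Hence some $a\succ1$ in $K$ has $\psi(vf-va)>\psi(va)$, and then $f^\dagger\sim a^\dagger$.
\end{proof}

\section{Free Embeddings}\label{free}

\noindent
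\emph{In this section $L$ is a closed field, $E$ is an oriented field, and $F$ is a good subfield of $L$ with $C_F=R_F[i]$, where $R_F:=F\cap R_L$.} By an embedding $j\colon F\to E$ we mean a dv-field embedding with $ji=i$ and $jR_F\subseteq R_E$. We also write $j$ for the induced map on values.

Call $j$ \emph{compatible} if each $\beta\in\Gamma_F$ with $j\beta\in S_E$ is the value of some $u\in F$ such that $u\in P_L^\eps$ and $ju\in P_E^\eps$ for some $\eps$. Nothing is required of values that $E$ has not oriented. Call $j$ \emph{free} if it is compatible and
$$j^{-1}(E^\dagger)\ =\ F^\dagger .$$
Both properties persist when $E$ is replaced by an elementary extension.

A \emph{tower over $F$} is a continuous chain $(F_\rho)_{\rho\le\lambda}$ of good subfields of $L$ with $F_0=F$, in which $F_{\rho+1}$ is a hull of $F_\rho(g)$ for some $g$ with $g^\dagger\in F_\rho\setminus F_\rho^\dagger$. Each $F_\rho$ is d-algebraic over $F$ and has constant field $C_F$. By \eqref{dagger},
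\begin{equation}\label{level}
F_{\rho+1}^\dagger\ \subseteq\ F_\rho+I .
\end{equation}
Call $j$ \emph{safe} if it is compatible and, for every tower over $F$ and every extension of $j$ to an embedding $j\colon F_\lambda\to E$, all $\beta\in\Gamma_{F_\lambda}$ with $j\beta\in S_E$ lie in $\Gamma_F$.

\begin{lemma}\label{safe}
A safe embedding $j\colon F\to E$ extends to a free embedding $F_\lambda\to E$, for some tower over $F$.
\end{lemma}

\begin{proof}
We build the tower and extend $j$ by recursion, taking unions at limits. By safety, $j$ is compatible at every stage. Suppose $j$ is not free on $F_\rho$. Take $s\in F_\rho\setminus F_\rho^\dagger$ and $g\in L$, $g^*\in E$ with $g^\dagger=s$ and $(g^*)^\dagger=js$.

For $a\in F_\rho^\times$, the element $s-a^\dagger$ is active by (F3). Its image is $(g^*/ja)^\dagger$, whose value lies in $\Psi_E\subseteq S_E$. By compatibility, $s-a^\dagger$ is positive exactly when its image is. So (O2) gives $g\succ a\Leftrightarrow g^*\succ ja$.

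Thus $vg$ and $vg^*$ realize corresponding cuts in the divisible groups $\Gamma_{F_\rho}$ and $j\Gamma_{F_\rho}$. Therefore $j$ extends to $F_\rho(g)$ by $g\mapsto g^*$, and then to a hull of that field in $L$. The recursion stops because $L$ is a set.
\end{proof}

\noindent
Freeness is what allows us to choose a new half-plane without spoiling later choices.

\begin{lemma}\label{step}
Suppose $j\colon F\to E$ is free, $C_F=C_L$, and $s\in F\setminus F^\dagger$. Then there is an admissible triple $(js,u,\eps)$ in $E$ with the following property. If $E_1$ is an elementary extension of $E$, and $E'$ is an oriented extension of $E_1$ satisfying \eqref{outcome} for this triple and $E_1$, then $j$ extends to a free embedding $F'\to E'$ with $s\in(F')^\dagger$.
\end{lemma}

\begin{proof}
Suppose $js+E^\dagger$ has an unoriented value of the form $j\beta$ with $\beta\in\Gamma_F$. Since $C_F=C_L$, there is $u_0\in F\cap P_L^\eps$ with value $\beta$, for some $\eps$, and we take $u:=ju_0$. If the unoriented value is not of this form, take any $u$ with that value. If there is no unoriented value, take any $u\in P_E^\eps$. In all cases $j\colon F\to E'$ is compatible.

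We show that it is safe; then Lemma~\ref{safe} finishes the proof. Identify a tower over $F$ with its image in $E'$. As $S_{E'}\subseteq\Gamma_{E_1}$, it is enough to prove by induction on $\rho$ that
$$\Gamma_{F_\rho}\cap\Gamma_{E_1}\ =\ \Gamma_F .$$
Only the successor step needs an argument. Let $f\in F_{\rho+1}^\times$ and $f\asymp a\in E_1$. By \eqref{level} there is $b\in F_\rho$ with $b\equiv f^\dagger\equiv a^\dagger$. Let $b_0\in F$ be $b$ itself if $b\in F$, and otherwise a best approximation to $b$, which exists by (F5).

If $b-b_0$ were active, its value would equal $v(a^\dagger-b_0)\in\Gamma_{E_1}$, and so would lie in $\Gamma_F$ by the inductive assumption. This is impossible for a best approximation, since $C_{F_\rho}=C_F$. Hence $b_0\equiv a^\dagger$, so $b_0\in E_1^\dagger$ by (F3), and then $b_0\in F^\dagger$ by freeness. Since $f^\dagger\equiv b_0$, we get $vf\in\Gamma_F$.
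\end{proof}

\subsection*{Extensions of closed subfields}
The following dichotomy is adapted from \cite[Section~16.1]{ADH}. Its second alternative corresponds to case (b) of \cite[Proposition~4.1]{R}.

\begin{lemma}\label{dich}
Suppose $F\ne L$, $F^\dagger=F$, $C_F=C_L$, and $\Gamma_F^{<}$ is cofinal in $\Gamma_L^{<}$. Then one of the following holds.
\begin{enumerate}
\item[(i)] For some $y\in L\setminus F$, the set $v(y-F)$ has no maximum.
\item[(ii)] For every $f\in L^\times$ with $vf\notin\Gamma_F$ there is $a\in F^\times$ with $v\big((f/a)^\dagger\big)\notin\Gamma_F$. Moreover, there are $g_n\in L^\times$ and $a_n\in F^\times$ with $g_n^\dagger=a_ng_{n+1}$ such that the values $\mu_n:=v(g_n^\dagger)$ lie outside $\Gamma_F$ and are strictly increasing.
\end{enumerate}
In either case $L$ is not d-algebraic over $F$.
\end{lemma}

\begin{proof}
Assume (i) fails. Then each $y\in L\setminus F$ has a best approximation $b$, and $v(y-b)\notin\Gamma_F$. If $vf\notin\Gamma_F$, then $f^\dagger\notin F=F^\dagger$, and a best approximation $a^\dagger$ to $f^\dagger$ gives the first statement of (ii).

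Start with any $f_0$ such that $vf_0\notin\Gamma_F$. Recursively choose $b_n\in F^\times$ so that $g_n:=f_n/b_n$ and $f_{n+1}:=g_n^\dagger$ satisfy $vf_{n+1}\notin\Gamma_F$. Put $a_n:=b_{n+1}$.

By cofinality there is $\nu\in\Psi_F$ with $\nu>\mu_n$. We have $\nu-\mu_n=(\nu-va_n)-vg_{n+1}$ and $\psi(vg_{n+1})=\mu_{n+1}\notin\Gamma_F$. Together with \eqref{contract} this gives $\mu_n<\psi(\nu-\mu_n)\le\mu_{n+1}$; this is the argument of \cite[Lemma~2.8]{R}.

It follows that the $vg_n$ are $\Q$-linearly independent over $\Gamma_F$, so $g_0$ is d-transcendental over $F$. In case (i), use (F5).
\end{proof}

\section{The Embedding Theorem}\label{embed}

\noindent
A \emph{move} consists of an $\cL$-formula $\pi(q)$ and a recursive set $\Pi(q)$ of first-order conditions on a pair of structures $E,E'$, with $q$ a tuple in $E$. Each $\Pi(q)$ includes the statement that $E'$ is an oriented extension of the oriented field $E$. We use the following moves.
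\begin{enumerate}
\item[(M1)] For each $\eps$: here $q=(s,u)$, the formula $\pi$ says that $(s,u,\eps)$ is admissible, and $\Pi$ says that \eqref{outcome} holds.
\item[(M2)] Here $\pi$ is trivial, and $\Pi$ says that $\Gamma_{E'}=\Gamma_E$, that $S_{E'}=S_E$, and that new names $t_1,t_2,\dots$ denote elements of $R_{E'}$ that are algebraically independent over $C_E$.
\item[(M3)] Here $\pi$ is trivial, and $\Pi$ says that $E'$ is closed.
\end{enumerate}
By Section~\ref{ext}, whenever $E\models\pi(q)$ there is an $E'$ satisfying $\Pi(q)$.

Let $\cC$ be an elementary class of oriented fields with a distinguished tuple $p$. Call $\cC$ \emph{persistent} if for each $E\in\cC$, each move, and each $q$ with $E\models\pi(q)$, there are an elementary extension $E_1$ of $E$ and an $E'\in\cC$, with the same $p$, such that $(E_1,E')$ satisfies $\Pi(q)$.

By Robinson's joint consistency theorem, we can then arrange that $E_1$ expands to an elementary extension of any given expansion of $E$. We can also arrange that the pair is as saturated as we like. We describe this as \emph{making the move in $\cC$}, and rename $E_1$ as $E$.

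\begin{theorem}\label{embthm}
Let $\cC$ be persistent and $L$ closed. Let $B\subseteq L$ be a subfield as in Section~\ref{free}, with $\Gamma_B^{<}$ cofinal in $\Gamma_L^{<}$, and let $p$ be a tuple in $B$. Suppose $B$ has a safe embedding into a member of $\cC$. Then $L$ embeds as an $\cL$-structure into a closed member of $\cC$. Here all embeddings are to send $p$ to the distinguished tuple.
\end{theorem}

\subsection*{The proof of the embedding theorem}
Call $F$ with $B\subseteq F\subseteq L$ \emph{realizable} if it has a free embedding into a member of $\cC$. By Lemma~\ref{safe}, some $F$ is realizable.

The union $F$ of a chain of realizable fields is realizable, by compactness. Indeed, freeness is expressed by one sentence for each $\beta\in\Gamma_F$ and one for each $s\in F\setminus F^\dagger$, and each of these sentences is satisfied by the embeddings of all large enough members of the chain.

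So we can fix a maximal realizable $F$. By (F1), all subfields of $L$ containing $F$ are $\omega$-free. We shall prove that $F=L$. The theorem then follows by making move (M3).

\begin{lemma}\label{closedF}
We have $C_F=C_L$ and $F^\dagger=F$.
\end{lemma}

\begin{proof}
Identify $F$ with its image under a free embedding into $E\in\cC$. Suppose $c\in R_L\setminus R_F$. Make move (M2) in $\cC$. Every interval of $R_{E'}$ with endpoints in $R_F$ contains elements outside $R_E$. So by saturation some $c^*\in R_{E'}\setminus R_E$ realizes the cut of $c$ over $R_F$.

Let $D$ be the algebraic closure of $C_F(c)$ in $C_L$, and let $G\subseteq L$ be a hull of $F(D)$. By (F2) and (F4), the assignment $c\mapsto c^*$ extends to an embedding $G\to E'$ over $F$, which we treat as an inclusion. It is compatible because $\Gamma_G=\Gamma_F$ and $S_{E'}=S_E$. Also $D\cap C_E=C_F$, since $c$ is algebraic over $C_F(d)$ for every $d\in D\setminus C_F$.

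Let $b\in G$ lie in $(E')^\dagger=E^\dagger+I$. If $b\notin F+I$, then a best approximation $b_0\in F$ gives an active element $b-b_0\sim d\fm$ with $\fm\in F$ and $d\in D\setminus C_F$. As $d\notin C_E$, this contradicts $b\in E+I$. So $b\equiv b_0$ for some $b_0\in F\cap E^\dagger=F^\dagger$, and thus $b\in G^\dagger$. Hence $G$ is realizable, contradicting maximality.

Therefore $C_F=C_L$. Now Lemma~\ref{step} and move (M1) give $F^\dagger=F$.
\end{proof}

\noindent
Thus $F$ is closed, and after move (M3) we have a closed extension of $F$ in $\cC$. It remains to exclude the two alternatives of Lemma~\ref{dich}.

\begin{lemma}\label{imm}
Alternative \textup{(i)} of Lemma~\ref{dich} does not hold.
\end{lemma}

\begin{proof}
Suppose it holds for $y$, and let $G\subseteq L$ be a hull of $F\langle y\rangle$. Then $G$ is an immediate extension of $F$, and $G^\dagger=F+I$. Take a closed $E\in\cC$ extending $F$, and make move (M2), with $(E,E')$ highly saturated. Then $(E')^\dagger=E+I$.

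Every embedding $j\colon G\to E'$ over $F$ is compatible. It is free provided $jb\notin E+I$ for all $b\in G\setminus(F+I)$. By saturation, it suffices to achieve this for finitely many such elements $b_1,\dots,b_m$. We start with an embedding into $E$ and deform it $m$ times, using one new constant each time.

By saturation, (F5), and (F2), we may regard $G$ as a subfield of $E$. Take $z\in E$ slow over $G$, and let $G_1\subseteq E$ be a hull of $G_z$. Let $D_k$ and $D^{(k)}$ be the algebraic closures in $C_{E'}$ of $C_F(t_1,\dots,t_k)$ and $C_F(t_k)$, respectively. Then
$$D_{k-1}\cap D^{(k)}\ =\ C_F\ =\ D_m\cap C_E .$$
For $1\le k\le m$, choose in $E'$ a hull $M_k$ of $G_1(D^{(k)})$ and a hull $N_k$ of $M_k(D_k)$. Put $N_0:=G_1$. Then $N_k$ is a hull of $G_1(D_k)$. By best approximation in $G_1$, each $h\in N_k\setminus(G_1+I)$ can be written as
\begin{equation}\label{split}
h=e+r,\qquad r\text{ active},\quad r\sim d\fm,\quad e,\fm\in G_1,\quad d\in D_k\setminus C_F .
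\end{equation}

\medskip\noindent
\emph{Claim.} Let $b\in G\setminus(F+I)$, and let $e\in G_1$ satisfy $v(e-a)=v(b-a)$ for all $a\in F$. Then some embedding $\sigma\colon G_1\to M_k$ over $F$ sends $e$ to $e+t_kz^\dagger$.

\medskip\noindent
The values $v(b-a)$ lie in $\Psi_F$ and have no maximum, and $vz^\dagger>\Psi_F$. So (F5) yields isomorphisms
$$F\langle b\rangle\ \cong\ F\langle e\rangle\ \cong\ F\langle e+t_kz^\dagger\rangle$$
over $F$ matching the generators. These fields are $\omega$-free, since the first is contained in $L$. They have value group $\Gamma_F$, so $z$ is slow over each of them. By (F6), the second isomorphism extends to an embedding of $F\langle e\rangle_z$ into $M_k$ that fixes each $z_n$.

Now $G_1$ and $F\langle e\rangle_z$ both have d-transcendence degree $2$ over $F$. They have the same constants, and their value groups have the same divisible hull. Hence $G_1$ is a hull of $F\langle e\rangle_z$, and (F2) proves the claim.

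\medskip
We now construct embeddings $j_k\colon G\to N_k$ over $F$ such that $j_kb_l\notin G_1+I$ for $1\le l\le k$. Let $j_0$ be the inclusion, and suppose $j_{k-1}$ is given. If $j_{k-1}b_k\equiv e$ for some $e\in G_1$, then the claim applies to $b_k$ and $e$, and we take $\sigma$ as provided there. Otherwise, let $\sigma\colon G_1\to M_k$ be the inclusion. By (F4) and (F2), extend $\sigma$ to an embedding $N_{k-1}\to N_k$ that fixes $D_{k-1}$ pointwise. Put $j_k:=\sigma\circ j_{k-1}$.

Suppose $h\in N_{k-1}\setminus(G_1+I)$, and write $h$ as in \eqref{split}, with $d\in D_{k-1}\setminus C_F$. Then $\sigma h=\sigma e+\sigma r$, where $\sigma r\sim d\cdot\sigma\fm$ is active and $\sigma e,\sigma\fm\in M_k$. As $d\notin D^{(k)}=C_{M_k}$, we get $\sigma h\notin M_k+I$, and so $\sigma h\notin G_1+I$.

This takes care of $b_l$ for $l<k$, and of $b_k$ when $\sigma$ is the inclusion on $G_1$. In the remaining case $j_kb_k\equiv e+t_kz^\dagger$. This is not in $G_1+I$, because $z^\dagger$ is active and $t_k\notin C_F$.

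Finally, \eqref{split} and $D_m\cap C_E=C_F$ give $j_mb_l\notin E+I$ for all $l$. So $G$ is realizable, a contradiction.
\end{proof}

\begin{lemma}\label{nested}
Alternative \textup{(ii)} of Lemma~\ref{dich} does not hold.
\end{lemma}

\begin{proof}
Suppose it does, with $g_n,a_n,\mu_n$ as stated there. Take $c_n\in C_F^\times$ and signs $\eps_n$ such that $c_ng_n^\dagger\in P_L^{\eps_n}$.

\medskip\noindent
\emph{Claim.} Some $E\in\cC$ is an oriented extension of $F$ and contains nonzero elements $g_n^*$ with the following properties for all $n$, where $\mu_n^*:=v\big((g_n^*)^\dagger\big)$:
\begin{enumerate}
\item[(a)] $(g_n^*)^\dagger=a_ng_{n+1}^*$ and $c_n(g_n^*)^\dagger\in P_E^{\eps_n}$;
\item[(b)] $vg_n^*$ realizes the same cut in $\Gamma_F$ as $vg_n$;
\item[(c)] if $f\in E^\times$, $vf\in S_E$, $a\in F^\times$, and $v\big((f/a)^\dagger\big)=\mu_n^*$, then $n\ge1$ and $vf=\mu^*_{n-1}$.
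\end{enumerate}

\medskip\noindent
By compactness it suffices to fix $N$ and obtain (a), (c) for $n<N$ and (b) for $n\le N$. Take a highly saturated closed $K\in\cC$ extending $F$. Choose $\fm,\fn\in K$ such that $v\fm$ realizes the cut of $vg_N$ in $\Gamma_F$ and $\fn$ is slow over $F$. We now make finitely many moves in $\cC$, carrying $K$ and the earlier fields along as predicates.

First make move (M2). Then make move (M1) to obtain $g_N^*$ with
$$(g_N^*)^\dagger\ =\ \fm^\dagger+t_1\fn^\dagger .$$
This orients no new value, since all active values are oriented already. The right-hand side is not in $K+I$, so $vg_N^*\notin\Gamma_K$ by \eqref{newvalue}. The difference $vg_N^*-v\fm$ is infinitesimal with respect to $\Gamma_F$. By cofinality, $vg_N$ is not infinitesimally close to any element of $\Gamma_F$. Hence (b) holds for $N$.

Let $n<N$, and suppose $g_{n+1}^*$ has just been obtained and satisfies (b). By \eqref{newvalue}, its value lies outside the value group of the preceding field. That group contains $\Gamma_K$ and all values oriented so far. Hence the value of $s:=a_ng_{n+1}^*$ is unoriented and not in $\Gamma_K$. It realizes the same cut in $\Gamma_F$ as $\mu_n$, so it is active, by cofinality. Thus $(s,c_ns,\eps_n)$ is admissible, and $s$ is not yet a logarithmic derivative.

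Move (M1) now gives $g_n^*$ satisfying (a). By (a) and (O2), the values $vg_n^*$ and $vg_n$ have the same sign. Their absolute values compare in the same way with each $|\alpha|$, $\alpha\in\Gamma_F^{\ne}$, because $\mu_n^*$ and $\mu_n$ compare in the same way with $\psi(\alpha)$. This gives (b) for $n$.

In the final field $E$ we have $S_E=\Psi_K\cup\{\mu_0^*,\dots,\mu_{N-1}^*\}$, where the $\mu_k^*$ are distinct and not in $\Gamma_K$. Let $f$ and $a$ be as in (c), with $n<N$. If $vf\in\Gamma_K$, then $(f/a)^\dagger\in K+I$ cannot have value $\mu_n^*$. So $vf=\mu_k^*$ for some $k<N$, and
$$(f/a)^\dagger\ \equiv\ (g_{k+1}^*)^\dagger+b\qquad\text{with }b\in F.$$
If $k+1=N$, the right-hand side has its value in $\Gamma_K$. If $k+1<N$, its value is $\mu_{k+1}^*$ or $vb$. Hence $n=k+1$. This proves the claim.

\medskip
The $\mu_n^*$ lie outside $\Gamma_F$, and they are strictly increasing by the argument in Lemma~\ref{dich}. So the sign of a combination $\alpha+\sum_n q_n\,vg_n$, with $\alpha\in\Gamma_F$ and $q_n\in\Q$, is determined by $\alpha$, the $q_n$, and the cuts of the $vg_n$ in $\Gamma_F$. The same holds for the $g_n^*$. By (a) and (b), the assignment $g_n\mapsto g_n^*$ therefore defines an embedding of $F(g_0,g_1,\dots)$ over $F$. Extend it to an embedding $j\colon G\to E$ of a hull $G\subseteq L$ of that field.

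We show that $j$ is safe. Let $(G_\rho)$ be a tower over $G$ to which $j$ has been extended. We prove by induction on $\rho$ that
\begin{equation}\label{onlymu}
\beta\in\Gamma_{G_\rho}\setminus\Gamma_F,\quad j\beta\in S_E\quad\Longrightarrow\quad\beta\in\{\mu_0,\mu_1,\dots\}.
\end{equation}
Write $\beta=vf$ with $f\in G_\rho$. By (c), it suffices to find $a\in F^\times$ such that $v\big((f/a)^\dagger\big)$ is one of the $\mu_n$. For $\rho=0$, write $\beta=\alpha+\sum_nq_n\,vg_n$ and take $a$ with $va=\alpha$. The limit step is trivial.

For $\rho=\tau+1$, take $a\in F^\times$ with $\gamma:=v\big((f/a)^\dagger\big)\notin\Gamma_F$, as in Lemma~\ref{dich}(ii). The value $\gamma$ is active, so it lies in $\Gamma_{G_\tau}$ by \eqref{level}. Also $j\gamma\in\Psi_E\subseteq S_E$. By the inductive assumption, $\gamma$ is one of the $\mu_n$. This proves \eqref{onlymu}.

By (a) and \eqref{onlymu}, the embedding $j$ is compatible and safe. Lemma~\ref{safe} now contradicts the maximality of $F$.
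\end{proof}

\noindent
So $F=L$, and Theorem~\ref{embthm} is proved. \qed

\section{The Model Companion}\label{companion}

\noindent
Let $T$ be the $\cL$-theory of closed complex $H$-fields. It is inductive by (F3). So to obtain a model companion, we have to axiomatize its existentially closed models.

\subsection*{Certificates}
Fix an existential $\cL$-formula $\varphi(p)$. Let $W_\varphi$ be the least set of $\cL$-formulas in the variables $p$ such that:
\begin{enumerate}
\item[(W1)] the formula ``every element is a logarithmic derivative, and $\varphi(p)$'' is in $W_\varphi$;
\item[(W2)] $W_\varphi$ is closed under finite disjunctions;
\item[(W3)] if $\theta\in W_\varphi$, if $(\pi,\Pi)$ is a move, and if $\eta(p,q,w)$ is a formula such that $\Pi(q)$ proves
$$E\models\eta(p,q,w)\ \Longrightarrow\ E'\models\theta(p),$$
then $\exists q\,\exists w\,\big(\pi(q)\wedge\eta(p,q,w)\big)$ is in $W_\varphi$.
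\end{enumerate}
The set $W_\varphi$ is recursively enumerable, uniformly in $\varphi$. Let $\cC_\varphi$ be the class of oriented fields with a tuple $p$ that satisfies no formula of $W_\varphi$.

\begin{lemma}\label{cert}
\mbox{}
\begin{enumerate}
\item[(i)] If an oriented field $E$ satisfies $\theta(p)$ with $\theta\in W_\varphi$, then some closed d-algebraic oriented extension $M$ of $E$ satisfies $\varphi(p)$. If $R_E$ is a countable subfield of $\R$, we can arrange the same for $R_M$.
\item[(ii)] The class $\cC_\varphi$ is persistent, and no closed member of it satisfies $\varphi(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by induction on the construction of $\theta$, carrying out the moves as in Section~\ref{ext}.

For (ii), let $E\in\cC_\varphi$ and $E\models\pi(q)$. Suppose the elementary diagram of $E$, together with $\Pi(q)$ and the conditions $E'\models\neg\theta(p)$ for $\theta\in W_\varphi$, is inconsistent. By compactness and (W2), there are $\theta$ and $\eta$ as in (W3) such that $E$ satisfies $\exists w\,\eta(p,q,w)$. Then $p$ satisfies a formula of $W_\varphi$ in $E$, a contradiction. The last statement holds by (W1).
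\end{proof}

\subsection*{The axioms}
Let $\Pi_{\mathrm s}$ be the following recursive set of conditions on a pair $K,E$ with new names $z_0,z_1,\dots$:
\begin{itemize}
\item $K$ is closed, and $E$ is an oriented extension of $K$;
\item $z_0$ is slow over $K$, and $z_{n+1}'=z_n^\dagger\in P_E^+$ for all $n$;
\item for all $n$, each $\beta\in S_E$ with $\beta<vz_n^\dagger$ lies in $\Psi_K\cup\{vz_k^\dagger:k<n\}$.
\end{itemize}
By Lemma~\ref{slow}, every closed $K$ belongs to such a pair.

Let $T^*$ consist of $T$ and all sentences $\forall p\,\big(\eta(p)\to\varphi(p)\big)$, where $\varphi$ is existential and, for some $\theta\in W_\varphi$, the theory $\Pi_{\mathrm s}$ proves that $K\models\eta(p)$ implies $E\models\theta(p)$. This set of axioms is recursively enumerable.

\begin{prop}\label{ec}
The models of $T^*$ are exactly the existentially closed models of $T$.
\end{prop}

\begin{proof}
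Let $K$ be existentially closed, and suppose $K\models\eta(p)$ with $\eta,\theta,\varphi$ as in an axiom. Take $E$ from Lemma~\ref{slow}. Then $E\models\theta(p)$, so $\varphi(p)$ holds in a closed extension of $K$ by Lemma~\ref{cert}(i). Hence it holds in $K$.

Conversely, let $K\models T^*$. Suppose an existential formula $\varphi(p)$, with $p$ in $K$, holds in a closed extension $L$ but fails in $K$. By compactness and the axioms of $T^*$, there are an elementary extension $K_1$ of $K$ and an $E\in\cC_\varphi$ such that $(K_1,E)\models\Pi_{\mathrm s}$. The field $K_1$ embeds over $K$ into an elementary extension of $L$. So we may assume $K_1=K$.

Use Lemma~\ref{slow} and Corollary~\ref{closure} to extend $L$ to a closed field $L'$ that is d-algebraic over $L_y$, where $y$ is slow over $L$ and all $y_n^\dagger$ lie in $P_{L'}^+$. The values $vy_n^\dagger$ are cofinal in $\Psi_{L'}$. Let $B\subseteq L'$ be a hull of $K_y$. By (F6) and (F2), there is an embedding $j\colon B\to E$ over $K$ with $jy_n=z_n$.

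Let $j$ be extended to any good subfield of $L'$ containing $B$, and let $\beta$ be a value of that subfield with $j\beta\in S_E$. Then $\beta$ is active, so $\beta<vy_n^\dagger$ for some $n$. By $\Pi_{\mathrm s}$, it lies in $\Psi_K$ or equals some $vy_k^\dagger$. Hence $j\colon B\to E$ is safe.

By Theorem~\ref{embthm}, the field $L'$ embeds into a closed member of $\cC_\varphi$. That member satisfies $\varphi(p)$, contradicting Lemma~\ref{cert}(ii).
\end{proof}

\subsection*{Decidability}
Let $\Pi_0$ be the theory of oriented fields $E$ with elements $z_n$ such that $z_0\succ1$, $z_0'=1$, and for all $n$:
\begin{itemize}
\item $z_{n+1}'=z_n^\dagger\in P_E^+$;
\item each $\beta\in S_E$ with $\beta<vz_n^\dagger$ equals $vz_k^\dagger$ for some $k<n$.
\end{itemize}
Let $\Q^{\mathrm a}$ be the field of algebraic numbers. The subfield $\Q^{\mathrm a}(x,\log x,\log\log x,\dots)$ of $\T[i]$ is $\omega$-free by (F1). A hull $E_0$ of it becomes a model of $\Pi_0$ when we take the real algebraic numbers for $R_{E_0}$ and orient only the values $vz_n^\dagger$.

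For an existential sentence $\sigma$, let $\sigma^+$ be an existential sentence saying that $\sigma$ holds after rescaling by some $\phi\ne0$.

\begin{prop}\label{cons}
An existential sentence $\sigma$ is consistent with $T$ if and only if $\Pi_0$ proves some $\theta\in W_{\sigma^+}$. In that case $\sigma$ holds in a closed field $M$ with $R_M=\R$ that is d-algebraic over $\C$.
\end{prop}

\begin{proof}
Suppose $\Pi_0$ proves $\theta\in W_{\sigma^+}$. Apply Lemma~\ref{cert}(i) to $E_0$, extend the constants to $\C$ by Lemma~\ref{const}, and apply Corollary~\ref{closure}. This gives a closed field satisfying $\sigma^+$ that is d-algebraic over $\C$. Rescaling preserves the last property, and yields $M$.

Conversely, let $L$ be a closed field satisfying $\sigma$, and suppose $\Pi_0$ proves no element of $W_{\sigma^+}$. Then some $E\in\cC_{\sigma^+}$ is a model of $\Pi_0$. Form $L'$ and $(y_n)$ as in the previous proof, and rescale $L'$ by $1/y_0'$. Now $L'\models\sigma^+$ and $y_0'=1$, and still $y_{n+1}'=y_n^\dagger\in P^+_{L'}$.

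Let $B\subseteq L'$ be a hull of $\Q^{\mathrm a}(y_0,y_1,\dots)$. The assignment $y_n\mapsto z_n$ extends to an embedding $B\to E$, which is safe for the same reason as before. Theorem~\ref{embthm} and Lemma~\ref{cert}(ii) give a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{ec}, the theory $T^*$ is the model companion of $T$. The set of existential sentences inconsistent with $T$ is recursively enumerable. By Proposition~\ref{cons}, so is the set of those consistent with $T$. Hence consistency of existential sentences with $T$ is decidable.

Given a sentence $\tau$, search for a proof from $T^*$ that $\neg\tau$ is equivalent to an existential sentence $\sigma$. The search succeeds by model completeness. Then $T^*\vdash\tau$ if and only if $\sigma$ is inconsistent with $T$.
\end{proof}

\section{Fields of Complex Transseries}\label{series}

\noindent
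We follow the idea of \cite{H}. In place of the grid-based supports used there, we allow all well-based supports inside a finite-dimensional group of monomials. A series is \emph{purely infinite} if all monomials in its support are $\succ1$.

\subsection*{The construction}
We build a chain of oriented fields $\F$ with $R_\F=\R$. Each comes with a $\C$-vector space $A\subseteq\F$ of purely infinite series and an ordered multiplicative copy $\ex^A$ of $A$. The field $\F$ is the union of the Hahn fields $\C[[\ex^{A_0}]]$ over the finite-dimensional subspaces $A_0\subseteq A$. Its derivation acts termwise, with $(\ex^a)'=a'\ex^a$.

At the start, $A=\bigoplus_n\C\ell_{n+1}$, with
$$\ell_n=\ex^{\ell_{n+1}},\qquad \ell_0=x,\qquad \ell_{n+1}'=1/(\ell_0\cdots\ell_n).$$
Choose half-planes $H_n\subseteq\C$ containing $1$. A monomial $\prod_n\ell_n^{c_n}$ is declared to be $\succ1$ if its first nonzero exponent $c_n$ lies in $H_n$. We orient just the values $v\ell_n^\dagger$, making $c\ell_n^\dagger$ positive for $c\in H_n$.

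At a successor step, take a purely infinite $f\in\F\setminus A$ and an admissible triple $(f',u,\eps)$. Orient $vu$ by $(u,\eps)$ and replace $A$ by $A+\C f$. Order the new monomials by $v(\ex^a):=a'+I\in V$, with $V$ as in the proof of Lemma~\ref{exp}. At limit steps, take unions.

\begin{lemma}\label{hahn}
Each $\F$ in the chain is an oriented field, with $\F^\dagger=\partial A+I$. Each successor step satisfies \eqref{outcome} for the chosen triple.
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_k$ be a basis of $A_0$. The derivation is well defined on $\C[[\ex^{A_0}]]$, since it equals $\sum_la_l'\partial_l$, where $\partial_l$ multiplies each monomial by its exponent of $\ex^{a_l}$. The value group, with $\psi(v\ex^a)=v(a')$, is an $H$-couple: at the start by inspection, and afterwards by Lemma~\ref{couple}. Since $\gamma\mapsto\gamma'$ is strictly increasing, termwise differentiation makes $\F$ a dv-field with constant field $\C$. Condition (O2) holds by construction.

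The spaces
$$A_0\ =\ \C\ell_1+\cdots+\C\ell_{n+1}+\C f_1+\cdots+\C f_k,$$
in which each $f_l$ lies in the Hahn field given by the preceding summands, form a directed family with union $A$. For such $A_0$, the field $F:=\C[[\ex^{A_0}]]$ is a spherically complete differential subfield. By induction on $k$, all nonzero elements of $A_0$ are $\succeq\ell_{n+1}$. So $\max\Psi_F=v\ell_n^\dagger$.

This maximum is the only element of $\Gamma_F$ outside $(\Gamma_F^{\ne})'$, by \cite[9.2.1]{ADH}. Thus each nonzero $s\in F$ satisfies $s\sim t'$, where $t$ is a constant multiple of $\ell_{n+1}$ or of a monomial $\neq1$ of $F$. Subtracting such derivatives transfinitely often gives $s\in\partial F+\C\ell_{n+1}'$. Hence $\partial\F=\F$.

By (F1), $\F$ is $\omega$-free. It is newtonian by \cite[Theorem~15.0.1]{ADH}, which states that a dv-field with surjective derivation is newtonian if it is a directed union of spherically complete grounded dv-subfields. It is algebraically closed, as is each $F$. The remaining statements follow from \eqref{dagger} and (F3).
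\end{proof}

\noindent
We can always continue until $A$ contains all purely infinite elements of $\F$. The result is what we call a \emph{field of complex transseries}. By Lemma~\ref{hahn}, it is a closed complex $H$-field.

\subsection*{Solving systems}

\begin{prop}\label{realize}
Let $M$ be a closed field with $R_M=\R$ that is d-algebraic over $\C$. Let $x\in M$ satisfy $x\succ1$ and $x'=1$. Then $M$ embeds over $\C(x)$ into a field of complex transseries.
\end{prop}

\begin{proof}
Let $(\ell_n)$ be a logarithmic sequence for $x$ in $M$, and let $B\subseteq M$ be a hull of $\C(\ell_0,\ell_1,\dots)$. Then $\Gamma_B^{<}$ is cofinal in $\Gamma_M^{<}$. Start the construction with the half-planes that $M$ has at the values $v\ell_n^\dagger$. Then $B$ embeds into the first field $\F$. This embedding is safe, because all oriented values of $\F$ come from $B$. Extend it to a free embedding by Lemma~\ref{safe}.

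Suppose we have a free embedding $j\colon F\to\F$ and an element $s\in F\setminus F^\dagger$. Take a purely infinite $f$ with $f'\equiv js$; then $f\notin A$. Perform the successor step with the $u$ and $\eps$ provided by Lemma~\ref{step}. This extends $j$ to a free embedding of a larger subfield. Freeness persists at limit steps.

Eventually $F^\dagger=F$, and then $F=M$ by Lemma~\ref{dich}. Now complete the construction in any way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{solve}]
Given a system, let $\sigma$ say that it has a solution for some $x\succ1$ with $x'=1$. By Propositions~\ref{cons} and~\ref{realize}, the system is solvable in some field of complex transseries if and only if $\sigma$ is consistent with $T$. This is decidable, as we saw in the proof of Theorem~\ref{main}.

For the second part we use Berger's theorem \cite{B}, with tiles coded in binary. It says that no algorithm decides, given a finite set of forbidden rectangular blocks, whether some $\xi\colon\Z^2\to\{\pm1\}$ avoids them all.

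Let $K$ be a closed field containing $x\succ1$ with $x'=1$. Let $\ell,s\in K$ satisfy
\begin{equation}\label{ls}
x\ell'=1,\qquad s\succ1,\qquad s^\dagger\succeq1 .
\end{equation}
Such elements exist. For $m,n\in\Z$, the element $sx^m\ell^n$ is active and may replace $s$ in \eqref{ls}. Put $\xi^s_{m,n}:=1$ if $sx^m\ell^n$ and $sx^{m+1}\ell^n$ are both positive or both not, and $\xi^s_{m,n}:=-1$ otherwise.

An active $t$ is positive if and only if $t=g^\dagger$ for some $g\succ1$. It is not positive if and only if $t=g^\dagger$ for some nonzero $g\prec1$. So, with extra unknowns, we can effectively write down a system expressing that \eqref{ls} holds and that $\xi^s$ has a forbidden block at the origin. If no configuration avoids the blocks, this system is solvable in every such $K$.

Suppose instead that $\xi$ avoids them. Choose $\zeta\colon\Z^2\to\{\pm1\}$ with $\zeta_{m,n}\zeta_{m+1,n}=\xi_{m,n}$. The group $\Z\,vx+\Z\,v\ell_1$ acts freely on the values of elements $s$ as in \eqref{ls}, and the first field of the construction has no such elements. Whenever a new orbit appears, fix a monomial $\fm$ with value in it. Whenever the value of $\fm x^m\ell_1^n$ has to be oriented, put $\zeta_{m,n}\fm x^m\ell_1^n$ into $P^+$.

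In the resulting field of complex transseries every $\xi^s$ is a translate of $\xi$. So the system has no solution there. This reduction proves the second part, and also the undecidability of $T$.
\end{proof}

\section{Final Remarks}

\noindent
Our algorithms search for proofs, and we have no bound on their running time. It would be useful to replace the certificates of Section~\ref{companion} by axioms with a geometric meaning, in the spirit of \cite{CP}.

We have not shown that closed complex $H$-fields have the amalgamation property, which would make $T^*$ a model completion. What is missing is a treatment of slow elements over an arbitrary closed subfield. In Proposition~\ref{ec} we avoided this by adjoining a slow element once, at the very beginning.

Finally, by Propositions~\ref{cons} and~\ref{realize}, every system that is solvable in a closed complex $H$-field containing an element $x\succ1$ with $x'=1$ is solvable in actual complex transseries. We do not know whether the half-planes can be chosen so that a single field of complex transseries is a model of $T^*$.

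\end{document}
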